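\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,framed,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\un}{\mathsf u}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\Iso}{Iso}

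\title{Beyond quadratic forms: Linear equivalence of arbitrary functions in nearly polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two functions on $\F_p^n$ are linearly equivalent if an invertible linear change of variables turns one into the other. For functions given by tables of size $N=p^n$, exhaustive search decides this in time $N^{O(\log N)}$. Recent progress on group isomorphism has beaten that bound for bilinear and quadratic maps.

We give, for every fixed prime $p$, a deterministic algorithm that finds all linear equivalences between two \emph{arbitrary} functions in time $N^{O((\log\log N)^8)}$. Thus the exponent $n^2$ of exhaustive search becomes $\widetilde O(n)$, which is optimal up to logarithmic factors. The same improvement follows for affine, extended affine and CCZ equivalence of Boolean functions, for linear codes in terms of their dimension, and for vector spaces carrying any relations of bounded arity.

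The main tool is a structure theorem. Any coloring that breaks the symmetry of a large classical group reveals a new subspace, field, form or linear identification, at a cost that is small compared with the progress made. Its proof combines Weisfeiler--Leman refinement with the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao.
\end{abstract}

\tableofcontents

\section{Introduction}

For almost fifty years, a family of isomorphism problems shared the bound $N^{O(\log N)}$. The reason was the same each time: an object of size $N$ is generated by $\log N$ elements, and one can try all their images \cite{Mil78}. The best known member of the family is \textsf{Group Isomorphism}, and there the bound has now fallen. Sun \cite{Sun23} broke it for $p$-groups of class $2$ and exponent $p$; see also \cite{IMQSZ24}. Grochow, Ivanyos, Qiao and Sun \cite{GIQS26}, whose paper is the starting point of this one, treated $2$-groups of Frattini class $2$. They did so by testing equivalence of quadratic maps $\F_2^n\to\F_2^m$ in time $2^{O((n+m)^{1.5})}$. Sun \cite{Sun26} covered all groups of class $2$. Qiao and Zhang \cite{QZ26} have since given a polynomial-time algorithm for all finite groups and a $q^{O(n)}$-time algorithm for $3$-tensors, and finite rings followed \cite{ZWZ26}.

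All these objects obey algebraic laws. We ask what can be done when the map obeys none.

\begin{problem}[Linear equivalence]\label{prob:main}
Let $V=\F_p^n$ and $N=p^n$. Given the tables of $f,f'\colon V\to\{1,\dots,N\}$, compute
\[\Iso(f,f')=\{g\in\GL(V): gf=f'\},\qquad\text{where }(gf)(v)=f(g^{-1}v).\]
A nonempty answer is given by one of its elements and generators of $\Iso(f,f)$.
\end{problem}

Our main theorem is the following.

\begin{theorem}\label{thm:main}
For every fixed prime $p$, Problem~\ref{prob:main} can be solved deterministically in time
\[p^{O(n\log^8n)}=N^{O((\log\log N)^8)}.\]
\end{theorem}

Many equivalence problems are special cases. Write $\widetilde O(t)$ for $O(t\log^8(2t))$.

\begin{theorem}\label{thm:apps}
Fix a prime $p$. There are deterministic algorithms for the following problems.
\begin{enumerate}[label=(\alph*)]
\item Equivalence under $\GL(n,p)$ of two colorings of the $r$-tuples of vectors of $\F_p^n$, in time $p^{\widetilde O(rn)}$.
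\item Linear, affine, extended affine and CCZ equivalence of maps $\F_p^n\to\F_p^m$, in time $p^{\widetilde O(n+m)}$.
\item Permutation and monomial equivalence of linear codes with $p^n$ codewords over a field of characteristic $p$, in time $p^{\widetilde O(n)}$ times a polynomial in the length.
\end{enumerate}
\end{theorem}

We have not optimized the exponent $8$. The implied constants depend on $p$, and we do not reach polynomial time. For groups and bilinear maps themselves, the bounds of \cite{QZ26} are better than ours.

\subsection{The significance of linear equivalence}

\paragraph{A bottleneck for graph isomorphism.}
One motivation for \cite{GIQS26} is that groups stood in the way of improving Babai's quasipolynomial algorithm for graphs \cite{Bab16}. Problem~\ref{prob:main} plays the same role. It reduces to isomorphism of graphs with $N^{O(1)}$ vertices, by encoding the addition table of $V$. So any $N^{o(\log N)}$ algorithm for graphs must beat exhaustive search on it. Even the recently announced $N^{O(\log N)}$ bound for graphs \cite{HJ26} gives nothing here. Neither does Luks's recursion \cite{Luk82}, because $\GL(n,2)$ is primitive on the nonzero vectors and has order $N^{\Theta(\log N)}$.

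\paragraph{Boolean functions and codes.}
Luks \cite{Luk99} decided equivalence of Boolean functions under \emph{permutations} of the variables in time $2^{O(n)}$. For linear changes of variables there are fast algorithms from cryptography \cite{BDBP03,Din18}, whose analyses concern typical inputs. To our knowledge, no worst-case bound $2^{o(n^2)}$ has appeared in the literature. For codes, the algorithm in \cite{BCGQ11} is exponential in the length. Theorem~\ref{thm:apps}(c) is of interest for long codes, where trying all information sets costs up to $p^{\Theta(n^2)}$.

\paragraph{Difficulties specific to arbitrary functions.}
Fixing one argument of a $3$-tensor leaves a matrix, and linear algebra can take over. Fixing a vector of a general coloring produces no visible linear object. Nor can one hope that a few fixed vectors will separate all the others, since a quadric has a huge automorphism group. We must show that every failure to separate has a linear explanation. That explanation must also be found exactly and canonically, although additive combinatorics provides only approximate structure.

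\subsection{Our techniques}

\paragraph{Reduce linear equivalence to refinement.}
We search cosets of groups that are extensions of a $p$-group by a product of classical groups. A potential of size $\widetilde O(n)$ measures the classical factors. Each branching step lowers the potential in proportion to the logarithm of the number of branches, up to a polylogarithmic factor (Section~\ref{sec:frames}).

\paragraph{Reduce to at most two classical spaces.}
If the current group does not preserve $f$, we either shrink its $p$-part without branching, or obtain a non-invariant function on tuples from the natural modules of its classical factors (Section~\ref{sec:tuples}). The point is that a module of dimension $n^2$ is killed by $O(\log n)$ difference operators. We then localize to one or two factors (Section~\ref{sec:many}).

\paragraph{Find linear structure.}
We run the Weisfeiler--Leman algorithm and consider the subspaces that it defines from a few vectors (Section~\ref{sec:definable}). Suppose none of these gives progress. Repeatedly taking differences and conditioning turns any definable distribution into an almost uniform one on a coset of a definable subspace (Section~\ref{sec:polar}). We deduce that a few vectors define no small subspace outside their span (Section~\ref{sec:closure}). A Fourier argument then leaves only one possibility, a hidden quadratic form in characteristic $2$ (Section~\ref{sec:end}).

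\paragraph{Sources of the ideas.}
Combining the fixing of vectors with canonical subspaces goes back to the tensor algorithms of \cite{Sun23,IMQSZ24,GIQS26}. Our structure theorem plays the part of Babai's Split-or-Johnson routine \cite{Bab16}, and its use of closures is inspired by the model theory of finite structures with few types \cite{CH03}. The process in Section~\ref{sec:polar} is Ar{\i}kan's polarization \cite{Ari09}, whose two operations also drive \cite{GGMT25}. Square-root potentials for it appear in \cite{BGNRS22}, and the Freiman--Ruzsa theorem was used for polarization in \cite{ASSV24}. Section~\ref{sec:end} uses the symmetry argument of \cite{GT08,Sam07}. We know \cite{QZ26} only through the account in \cite{ZWZ26}, and do not use it.

\section{Preliminaries}

The prime $p$ is fixed, constants may depend on it, and $n$ is sufficiently large. Put
\[L=\lceil\log_2n\rceil,\qquad \eps=L^{-2},\qquad \psi(t)=e^{2\pi it/p}.\]
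From now on dimensions are over $\F_p$, and logarithms and entropies are to base $p$, unless stated otherwise. The trace to $\F_p$ is $\Tr$. We freely use the polynomial-time algorithms for orbits, point stabilizers, kernels and derived subgroups of permutation groups \cite{Ser03}.

\subsection{Classical spaces}

A \emph{classical space} is an $\F_q$-space $U$ of $\F_q$-dimension $m_U$, where $q=p^{e_U}$. It has either no form (\emph{linear type}), a nondegenerate alternating or Hermitian form, or a quadratic form with nondegenerate polar form. Put $\ell_U=\dim U=e_Um_U$. Let $S(U)$ be the corresponding group $\mathrm{SL}$, $\mathrm{Sp}$, $\mathrm{SU}$ or $\Omega$. Its index in the isometry group is at most $4q$. Isometries between classical spaces can be found in time $|U|^{O(1)}$ by constructing standard bases.

The trace identifies the $\F_p$-dual $U^*$ with the $\F_q$-dual. For linear type, $U$ and $U^*$ are the two \emph{sorts} of the space. Otherwise we identify $U^*$ with $U$, and there is one sort. A \emph{vector} is an element of a sort. For a tuple $A$ of vectors, $\spn A$ is its $\F_q$-span, taken in each sort separately.

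A tuple is \emph{regular} if the form, or the pairing of $U$ with $U^*$, is nondegenerate on its span. Its stabilizer in $S(U)$ is then $S(U')$ for the complementary classical space $U'$. After appending a vector to a regular tuple, one can restore regularity by appending at most one more.

An element $t\in S(U)$ is \emph{root-like} if it has order $p$ and $t-1$ has $\F_q$-rank at most $2$. It is described by four vectors. We call $U$ \emph{even symplectic} if $p=2$ and $S(U)=\mathrm{Sp}(U)$. In that case $\cQ(U)$ is the set of quadratic forms whose polar form is the given form $\beta$.

\begin{fact}[See \cite{Tay92}, and \cite{JP76} for (c)]\label{fact:classical}
There is a constant $m_0$ such that the following hold when $m_U\ge m_0$.
\begin{enumerate}[label=(\alph*)]
\item $S(U)$ is perfect, is generated by root-like elements, and is irreducible on $U$ over $\F_p$. Its orbits of nonzero vectors have size at least $|U|/q^2$.
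\item (Witt.) Two tuples of length at most $(m_U-m_0)/2$ lie in one orbit exactly when they have the same sorts, linear relations, and values of the forms or pairing.
\item $H^1(S(U),U)=H^1(S(U),U^*)=0$, unless $U$ is even symplectic.
\end{enumerate}
\end{fact}

Let $U$ be even symplectic and $\lambda\in\F_q^\times$. The map $Q\mapsto\Tr(\lambda Q)$ is a bijection from $\cQ(U)$ to the $\F_2$-quadratic forms with polar form $\Tr(\lambda\beta)$. This makes $\cQ(U)$ an affine space over $U^*$. It follows that the equivariant transform
\begin{equation}\label{eq:Qfourier}
F\longmapsto\Big(u\mapsto\sum_{Q\in\cQ(U)}F(Q)(-1)^{\Tr Q(u)}\Big)
\end{equation}
is injective on rational-valued functions. The group $S(U)$ fixes no element of $\cQ(U)$.

\subsection{Entropy}

We write $\HH$ for entropy, $\II$ for mutual information, and $\un_R$ for the uniform distribution on a subspace $R$. For distributions on a finite $\F_p$-space, the \emph{Ruzsa distance} is
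\[d[X;Y]=\HH(X-Y)-\tfrac12\HH(X)-\tfrac12\HH(Y),\]
computed with independent $X,Y$. Put $d[X]=d[X;X]\le\HH(X)$. The distance is symmetric, obeys the triangle inequality, does not increase under linear maps, and is at least $\frac12|\HH(X)-\HH(Y)|$; see \cite{GGMT25}.

\begin{theorem}[Polynomial Freiman--Ruzsa \cite{GGMT25,GGMT24}]\label{thm:pfr}
For every distribution $X$ on a finite $\F_p$-space there is a subspace $R$ with $d[X;\un_R]\le C_p\,d[X]$, where $C_p$ depends only on $p$.
\end{theorem}

The next statement follows from the entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma A.2]{GGMT25} and the triangle inequality.

\begin{fact}\label{fact:bsg}
If $X$, $Y$ and $Z=X+Y$ have equal entropies, then $\E_{z\sim Z}\,d[(X\mid Z=z)]\le6\,\II(X;Y)$.
\end{fact}

\section{Reduce linear equivalence to refinement of frames}\label{sec:frames}

\begin{definition}
A \emph{frame} $\cF$ consists of a flag $0=V_0<\dots<V_s=V$, classical spaces $U_1,\dots,U_r$, and an $\F_p$-isomorphism of each step $V_{t+1}/V_t$ with some $U_i$, some $U_i^*$, or $\F_p$. Let $a_i\ge1$ be the number of steps identified with $U_i$ or $U_i^*$. We write $\ell_i,m_i$ for $\ell_{U_i},m_{U_i}$, so that $\sum a_i\ell_i\le n$.

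Put $\Gamma=\prod S(U_i)$. Let $G_\cF\le\GL(V)$ consist of the maps that preserve the flag and act on the steps as an element of $\Gamma$, trivially on the steps $\F_p$. The frame is \emph{large} if $m_i>a_iL^3$ for all $i$.
\end{definition}

The map $G_\cF\to\Gamma$ is onto, and its kernel is a $p$-group. With brackets denoting indicators, define
\begin{align*}
\wt(U)&=6L^3\log_2\ell_U+2\log_2m_U+[U\text{ has linear type}]+1,\\
\Phi(\cF)&=\sum_i\Big((a_i+1)\ell_i\wt(U_i)+[U_i\text{ is symplectic}]\Big).
\end{align*}
Then $0\le\Phi(\cF)=O(nL^4)$.

A \emph{refinement} $R$ chooses flags of $\F_p$-subspaces in some of the $U_i$. Each quotient of consecutive terms, called a \emph{piece}, is either made a classical space, or is \emph{linked} by an isomorphism to another such piece or its dual. Inserting these flags, or their annihilators, into the steps of $\cF$ gives a frame $\cF[R]$. Put $\gain(R)=\Phi(\cF)-\Phi(\cF[R])$.

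A piece of $U$ is \emph{plain} if it has linear type over $\F_p$ and dimension at most $(1-\eps)\ell_U$. It is \emph{inherited} if it has the same field as $U$, and has a form exactly when $U$ does. The \emph{basic refinements} of a large frame are listed below. Each piece mentioned has at least half the dimension of its space, and all other pieces are plain.
\begin{enumerate}[label=(R\arabic*)]
\item All pieces of $U$ are plain.
\item One piece of $U$ has linear type over a proper extension of the field of $U$.
\item $U$ has linear type, and one piece has a form over the same field.
\item Inherited pieces of two different spaces are linked. The one of smaller weight keeps its structure.
\item One piece of $U$ is inherited, and is smaller than $U$.
\item $U$ is even symplectic, and is equipped with a form in $\cQ(U)$.
\end{enumerate}
In (R1) there is no lower bound on the dimensions of the pieces.

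\begin{lemma}\label{lem:gain}
Applied to $U_i$, the refinements (R1)--(R3) gain at least $a_i\ell_i/2$, (R4) gains at least $\ell_i/4$, (R5) gains at least $e_{U_i}$, and (R6) gains $1$. If $R$ combines basic refinements of disjoint sets of spaces, the gains add. Moreover, the product of the indices of the new groups $S(\cdot)$ in their isometry groups is $p^{O(\gain(R))}$.
\end{lemma}
\begin{proof}
An inherited piece has weight at most $\wt(U)$. A plain piece has weight at most $\wt(U)-1$, since the first term drops by at least $6L$. The distinguished pieces in (R2) and (R3) also have weight at most $\wt(U)-1$. In (R4), the coefficients $a_i+1$ and $a_{i'}+1$ are replaced by $a_i+a_{i'}+1$. In (R5), the plain pieces have total dimension at least $e_U$. The symplectic term rises by at most $1$. This gives the stated gains.

Each plain piece has index $p-1$ and contributes at least $2$ to the gain. The remaining index is $p^{O(\ell_U)}$ in (R2)--(R4), at most $4q$ in (R5), and $2$ in (R6).
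\end{proof}

Fix $f$ and a subgroup $G\le G_\cF$. Data depending on $g\in G$ are \emph{readable} if they can be computed from $gf$ in time $p^{O(nL)}$. The computation may use $f$ and $G$, but is not given $g$. A function $F$ on a $G$-set is called readable if $gF$ is. A \emph{tuple space} is a $\Gamma$-set $X=\prod X_i$, where $X_i$ is a product of $j_i=O(a_iL)$ sorts of $U_i$. The remaining sections prove two theorems about large frames.

\begin{theorem}\label{thm:tuples}
Suppose $G\le G_\cF$ maps onto $\Gamma$ and does not fix $f$. In time $p^{O(nL)}$ one can find either
\begin{enumerate}[label=(\alph*)]
\item a proper subgroup $G_1<G$ mapping onto $\Gamma$, such that the coset $gG_1$ is readable; or
\item a readable function $F\colon X\to\mathbb Q$ on a tuple space, not fixed by $\Gamma$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:refine}
Given $F\colon X\to\mathbb Q$ not fixed by $\Gamma$, one can find a nonempty combination $R$ of basic refinements with the following property. From $\gamma F$, for unknown $\gamma\in\Gamma$, one can compute a list of $p^{O(L^4\gain(R))}$ refinements that contains $\gamma R$. Both computations take time $p^{O(nL^4)}$.
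\end{theorem}

\begin{framed}
\noindent\textbf{Linear Equivalence Algorithm}

\noindent\textbf{Input:} A frame $\cF$ and $h\in\GL(V)$.

\noindent\textbf{Output:} Cosets contained in $\Iso(f,f')$ that together cover $\Iso(f,f')\cap hG_\cF$.
\begin{enumerate}
\item If $m_i\le a_iL^3$ for some $i$, use a basis of $U_i$ to cut its steps into copies of $\F_p$, obtaining $\cF'$. Recurse on $(\cF',h\tilde\gamma)$ for one lift $\tilde\gamma\in G_\cF$ of each $\gamma\in S(U_i)$, and return.
\item Set $G=G_\cF$.
\item If $G$ fixes $f$, output $hG$ when $hf=f'$, and return. Otherwise apply Theorem~\ref{thm:tuples}, treating $h^{-1}f'$ as $gf$. In case (a), read the coset $g_1G_1$, replace $(h,G)$ by $(hg_1,G_1)$, and repeat this step.
\item In case (b), apply Theorem~\ref{thm:refine}. For each listed $R'$ isomorphic to $R$, choose $\F_p$-linear automorphisms of the affected spaces carrying $R$ to $R'$. Lift them to $h'\in\GL(V)$ preserving the flag and acting trivially on the other steps. Recurse on $(\cF[R],hh'h'')$, where $h''$ runs through lifts of coset representatives of the new groups $S(\cdot)$ in their isometry groups.
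\end{enumerate}
A call is abandoned if a reading fails or exceeds its time or size bound.
\end{framed}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with the frame whose only space is $V$, of linear type over $\F_p$, and with representatives $h$ of the $p-1$ cosets of $\mathrm{SL}(V)$. Every output coset lies in $\Iso(f,f')$.

Conversely, let $hg$ be an equivalence with $g\in G_\cF$. Step 1 retains it, because $G_{\cF'}$ contains the kernel of $G_\cF\to S(U_i)$. Step 3 retains it by Theorem~\ref{thm:tuples}. In Step 4 the list contains $R'=gR$. Then $h'^{-1}g$ preserves the new flag and acts on the new spaces by isometries, so it lies in some $h''G_{\cF[R]}$. We do not need $G_{\cF[R]}$ to be a subgroup of $G$. Thus the output cosets have union $\Iso(f,f')$, and they yield the required generators.

Step 3 is repeated $O(n^2)$ times per call. In Step 1 there are at most $p^{a_i\ell_iL^3}$ branches, and $\Phi$ drops by at least $a_i\ell_i$. With Lemma~\ref{lem:gain}, this shows that each branching call lowers $\Phi$ by some $\Delta\ge1$ and has $p^{O(L^4\Delta)}$ children. Hence there are $p^{O(nL^8)}$ calls, and the total time has the same form.
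\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apps}]
For (a), color $V^r$, recording also membership in each summand and in the diagonal. A linear map preserving these subspaces has the form $(g,\dots,g)$.

CCZ equivalence is affine equivalence of the graphs of the two maps. Mark the hyperplane $t=1$ of $\F_p^{n+m}\oplus\F_p$, and mark the graph inside it. For extended affine equivalence, also mark $\F_p^m$ inside the hyperplane $t=0$. For affine equivalence mark $\F_p^n$ as well, and for linear equivalence mark in addition the point $(0,1)$.

For (c), color each vector by its multiplicity among the columns of a generator matrix of full row rank. For monomial equivalence, count columns up to scalars. Enforce $\F_q$-linearity by the graph of multiplication by a generator of $\F_q$, and use (a).
\end{proof}

\section{Reduce colorings of the space to functions of tuples}\label{sec:tuples}

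We prove Theorem~\ref{thm:tuples}. Let $P$ be the kernel of $G\to\Gamma$, so $|P|\le p^{n^2}$. Put $k=2pL$. Every $G$-set below has size $p^{O(nL)}$, and every construction takes time polynomial in that bound.

\begin{lemma}\label{lem:kill}
If $t_1,\dots,t_k$ are commuting operators with $t_i^p=1$ on an $\F_p$-space of dimension at most $n^2$, then $\prod_i(t_i-1)=0$.
\end{lemma}
\begin{proof}
Suppose the product is nonzero on $v$. Order the monomials in the symbols $t_i-1$ by degree and then lexicographically. Call a monomial $\mu$ standard if $\mu v$ is outside the span of the $\mu'v$ with $\mu'>\mu$. The vectors $\mu v$ for standard $\mu$ are independent, and divisors of standard monomials are standard. The largest $\mu$ with $\mu v\ne0$ is standard, has degree at least $k$, and has all exponents below $p$. It therefore has at least $2^{k/(p-1)}>n^2$ divisors, a contradiction.
\end{proof}

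\begin{definition}
A \emph{signal} on a $G$-set $\Omega$ is a nonzero map $c\colon G\to\F_p^\Omega$ such that $c(gh)=c(g)+gc(h)$ and $c(g)$ is readable.
\end{definition}

A readable non-invariant function gives a signal $c(g)=g1_Z-1_Z$, where $Z$ is a non-invariant level set. A signal can be restricted to a suitable orbit, pulled back along a surjective $G$-map, or composed with a module homomorphism that does not annihilate it.

\begin{lemma}\label{lem:descent}
There is a signal on an orbit of pairs $(O,z)$, where $O$ is a $P$-orbit in $V$ and the tuple $z$ has at most $(k+2)a_i$ vectors from each space $U_i$.
\end{lemma}
\begin{proof}
For $t=0,\dots,s$ we construct a signal on an orbit $\Omega_t$ of triples $(O,v+V_t,z)$ with $v\in O$. For $t=0$, use $f$ and the empty tuple.

Let $c$ be the signal on $\Omega_t$, and put $U=V_{t+1}/V_t$. Project $\Omega_t$ to the triples $y=(O,v+V_{t+1},z)$. The group $P$ is transitive on $O$ and acts trivially on $U$ and on $z$. So the fiber $B_y$ is an affine space over a subspace $T_y\le U$, and the stabilizer $P_y$ induces all its translations.

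Let $\Omega^{(d)}$ consist of the tuples $(y,b,u_1,\dots,u_d)$ with $b\in B_y$ and $u_i\in T_y$. Let $\partial^d\colon\F_p^{\Omega_t}\to\F_p^{\Omega^{(d)}}$ be the iterated difference at $b$ in the directions $u_i$. It is a module homomorphism.

Suppose first that $\partial^{k+1}c=0$. Take the largest $d$ with $\partial^dc\ne0$. The values of $\partial^dc$ do not depend on $b$, so it is a signal on the tuples $(y,u_1,\dots,u_d)$.

Now suppose $\partial^{k+1}c\ne0$. Let $P_y^0$ be the kernel of $P_y$ on $B_y$. The map $h\mapsto c(h)|_{B_y}$ is a homomorphism on $P_y^0$. Its image has dimension at most $n^2$, and conjugation by $P_y$ shows that the image is translation invariant. By Lemma~\ref{lem:kill}, $\partial^k$ kills it.

Consider the affine action $g*\phi=g\phi+\partial^kc(g)$ on $\F_p^{\Omega^{(k)}}$. On the functions on one fiber $B_y\times\{(u_1,\dots,u_k)\}$, the action of $P_y$ now factors through $T_y$. It has a fixed point, since the regular $T_y$-module has $H^1=0$, and the fixed point is unique up to a constant. Choose one in each fiber to obtain $\phi$. As $P$ is normal, $g*\phi$ is another such choice. So $g*\phi-\phi$ is constant on fibers, and $\Theta=-\partial\phi$ satisfies
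\[g\Theta-\Theta=\partial^{k+1}c(g).\]
Thus $\Theta$ is a readable non-invariant function on $\Omega^{(k+1)}$.

Regard $\Theta$ as integer valued, and choose points $b_y\in B_y$. For $\chi\in U^*$ put
\[\widehat\Theta(y,\bar u,\chi)=\sum_{b\in B_y}\Theta(y,b,\bar u)\,\psi(\chi(b-b_y)).\]
On these transforms $G$ acts by permuting the coordinates and multiplying them by $p$th roots of unity. Hence $\widehat\Theta^{\,p}$ is a readable function. If it is not invariant, it gives a signal. If it is invariant, then $\widehat{g\Theta}=\psi(c'(g))\widehat\Theta$ defines a readable cocycle $c'$ on its support. By Fourier inversion $c'\ne0$.

In every case we have removed $b$ and appended at most $k+2$ elements of $U$ or $U^*$. Restrict to an orbit. If the step is $\F_p$, the new coordinates are constant on that orbit and can be dropped.
\end{proof}

An \emph{extended tuple} is a tuple of vectors, regular in each space, together with one form in $\cQ(U_i)$ for each even symplectic $U_i$. Its stabilizer $\Gamma_z$ is a product of groups $S(U_i')$ and, for even symplectic spaces, full orthogonal groups. So $\Gamma_z/\Gamma_z'$ is an elementary abelian $2$-group, trivial for odd $p$. Here and below the complements $U_i'$ have large dimension because the frame is large.

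\begin{lemma}\label{lem:stabilizer}
There is a signal on an orbit of extended tuples with $O(a_iL)$ vectors from each $U_i$.
\end{lemma}
\begin{proof}
Take $(O,z)$ from Lemma~\ref{lem:descent} and $v\in O$. Enlarge $z$ to an extended tuple. We enlarge it further, by at most two vectors for each step, until $\Gamma_z'$ stabilizes $O$.

Suppose $\Gamma_z'$ stabilizes the $P$-orbit of $v+V_{t+1}$. The stabilizer of this coset in the preimage of $\Gamma_z'$ then maps onto $\Gamma_z'$. It acts on $(v+V_{t+1})/V_t$, an affine space over $U=V_{t+1}/V_t$. Its intersection with $P$ acts through the translations by a submodule $T$. Hence $\Gamma_z'$ acts on the quotient affine space over $U/T$.

The module $U/T$ is a direct sum of a trivial module and at most one natural module or its dual. The group $\Gamma_z'$ is perfect and has no even symplectic factor. By Fact~\ref{fact:classical}(c), the action has a fixed point. The image of $v$ differs from this point by some $u\in U$. Append $u$ to $z$ and restore regularity; nothing is needed if $U=\F_p$. Now $\Gamma_z'$ stabilizes the $P$-orbit of $v+V_t$. This proves that the required $z$ exists, and it can be found by enumeration.

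Pull the signal back to the orbit of the enlarged pair $(O,z)$. This orbit covers $\Gamma z$ with deck group $\Gamma_z/\Gamma_{O,z}$, which is an elementary abelian $2$-group and is trivial for odd $p$. For each generator $\tau$ of the deck group in turn, replace $c$ by $(\tau-1)c$ if the latter is nonzero. Since $(\tau-1)^2=0$, the resulting signal descends to $\Gamma z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tuples}]
Let $c$ be the signal on $\Omega$ given by Lemma~\ref{lem:stabilizer}. As $P$ is trivial on $\Omega$, the set $M=c(P)$ is a submodule of dimension at most $n^2$. The span $M'$ of $c(G)$ is a submodule too.

If $M'=M$, put $G_1=\{g:c(g)=0\}$. Linear algebra finds $h\in P$ with $c(h)=c(g)$, and then $gG_1=hG_1$. Thus $G=PG_1$. The kernel of $c|_P$ and the elements $h^{-1}g$, for generators $g$ of $G$, generate $G_1$. This is case (a).

Otherwise $c$ induces a nonzero cocycle $\bar c\colon\Gamma\to M'/M$. Suppose that for some $i$ there are commuting root-like elements $t_0,\dots,t_k\in S(U_i)$ with $\prod_s(t_s-1)M'\ne0$. For all commuting root-like sequences $\bar t$ of this length in $S(U_i)$, and all $\omega\in\Omega$, put
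\[F(\omega,\bar t)=\big((t_1-1)\cdots(t_k-1)\bar c(t_0)\big)(\omega).\]
This is well defined by Lemma~\ref{lem:kill} applied to $M$. The cocycle identity gives
\[(gF-F)(\omega,\bar t)=\big((t_0-1)\cdots(t_k-1)c(g)\big)(\omega).\]
So $F$ is readable and not invariant.

Suppose instead that all such products kill $M'$. They then kill $(M'/M)^*$ as well. Take $0\ne\lambda\in(M'/M)^*$. Choose a maximal sequence of commuting root-like elements of $S(U_1)$ with $\prod_s(t_s-1)\lambda\ne0$, and replace $\lambda$ by this product. The sequence has length at most $k$. Extend the vectors describing it to a regular tuple. Every root-like element of the stabilizer of that tuple fixes $\lambda$, by maximality, so the whole stabilizer does.

Repeat this for each space. We obtain $\lambda\ne0$ fixed by $\Gamma_z$, where $z$ is regular and has at most $8k$ vectors per space. Since $\Gamma_z$ is perfect, the homomorphism $\lambda\circ\bar c$ vanishes on it. Hence $F(\gamma z)=\lambda(\bar c(\gamma^{-1}))$ is well defined, and
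\[(gF-F)(\gamma z)=\lambda(\gamma^{-1}\bar c(g)).\]
Again $F$ is readable and not invariant.

In both cases, encode root-like elements by vectors, regard the values as integers, and extend $F$ by zero. Finally remove the quadratic forms by \eqref{eq:Qfourier}. This is case (b).
\end{proof}

\section{Reduce many classical spaces to at most two}\label{sec:many}

The following structure theorem is proved in Sections~\ref{sec:definable}--\ref{sec:end}. An algorithm is \emph{equivariant} if applying $\gamma\in\Gamma$ to its input applies $\gamma$ to its output, with lists regarded as sets.

\begin{theorem}\label{thm:local}
Consider one or two classical spaces with dimensions in $[\ell/10,\ell]$, where $\ell\le n$. Let $\varphi$ be a function on a product of $j$ of their sorts, not invariant under $\prod S(U)$. Put
\[K=2j+2L^2,\qquad\Lambda=KL^2,\]
and suppose $m_U\ge1000K$ for each space. An equivariant algorithm, running in time $p^{O(\Lambda\ell)}$, produces one of the following.
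\begin{description}
\item[Paid outcome.] A nonempty list of $p^{O(\Lambda\ell)}$ refinements of kinds (R1)--(R4).
\item[Free outcome.] Either a nonzero subspace of dimension less than $\eps\ell_U$ in a sort $U$, together with a refinement of kind (R5), or an element of $\cQ(U)$ for an even symplectic space $U$.
\end{description}
\end{theorem}

On an invariant input, we let this algorithm return nothing.

\begin{proof}[Proof of Theorem~\ref{thm:refine}]
We modify $F$ by equivariant operations, which can therefore be repeated on $\gamma F$.

Let $E_i$ denote averaging over $S(U_i)$-orbits. Since $F$ is not invariant, there is a nonempty set $I$ with
\[\prod_{i\in I}(1-E_i)\prod_{i\notin I}E_i\,F\ne0.\]
Replace $F$ by this function. It is invariant in the coordinates outside $I$, so we may fix those at values where it is not identically zero. Choose $z\in\prod_{i\in I}X_i$ with $F(z)\ne0$. For nonempty $J\subseteq I$, let $F_{J,z}$ be obtained by fixing the coordinates outside $J$ as in $z$. It is nonzero and has zero orbit averages, so it is not invariant.

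If $|I|=1$, apply Theorem~\ref{thm:local} to $F$. Its hypothesis holds because the frame is large. A free outcome gives a list of length one. A paid outcome gives a list of length $p^{O(L^4a_i\ell_i)}$, with gain at least $a_i\ell_i/2$. Either way we are done.

Let $|I|\ge2$. Each index with $j_i>1$ forms a \emph{block} by itself. Go through the other indices in order of decreasing $\ell_i$. Pair the first remaining index with the next if their dimensions are within a factor $10$, making a block. Otherwise call it \emph{leftover}. Apply Theorem~\ref{thm:local} to $F_{J,z}$ for each block $J$.

Suppose some block $J$ has a free outcome, in a sort $U$. Replace all coordinates in $J$ by a single $u\in U$, and define a new function as follows. For each value $z'$ of the other coordinates, run the algorithm on $F_{J,z'}$. If the outcome has the same kind and sort as at $z$, take the indicator of the subspace at $u$, or $\Tr Q(u)$ for a form $Q$. Otherwise take $0$. The new function is not invariant, and $\sum j_i$ has decreased. We start again with it.

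We may now assume that all blocks have paid outcomes. If there are leftover indices, let $i^*$ be the one of largest dimension $\ell^*$. The others have total dimension at most $\ell^*/9$. If $F_{\{i^*\},z}$ has a paid outcome, make $\{i^*\}$ a block too. Let $b$ be the sum of $j_i\ell_i$ over all indices in blocks.

Suppose $b<\ell^*/10$. Then $F_{\{i^*\},z}$ has a free outcome, and the other coordinates take at most $p^{\ell^*/4}$ values. Take the union, over these values, of the nonzero vectors or the forms given by free outcomes of the same kind and sort. It is nonempty and has size at most $p^{\ell^*/3}$. By Fact~\ref{fact:classical}(a) it is not invariant; for forms, apply that fact to their differences. Its indicator, transformed by \eqref{eq:Qfourier} if necessary, puts us in the case $|I|=1$.

In the remaining case, $\sum_{i\in I}j_i\ell_i\le13b$. Let $R$ combine one refinement from the list of each block. Given $\gamma F$, try every $z'\in\prod_{i\in I}X_i$ and every combination of refinements from the lists at $z'$. The choice $z'=\gamma z$ yields $\gamma R$. A singleton block contributes $O(L^4a_i\ell_i)$ to the logarithm of the number of choices, and gains at least $a_i\ell_i/2$. A pair with larger dimension $\ell$ contributes $O(L^4\ell)$, and gains at least $\ell/20$. This proves the bound on the list.

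There are $O(nL)$ restarts, and each computes one table in time $p^{O(nL^4)}$.
\end{proof}

\section{Definable subspaces}\label{sec:definable}

From now on we use the notation of Theorem~\ref{thm:local}, and $\Gamma=\prod S(U)$ refers to its one or two spaces. There are at most four sorts.

\subsection{Types and closures}

Form a finite structure on the disjoint union of the sorts and of the sets $\cQ(U)$ for even symplectic $U$. Its relations are these sets, the graphs of addition and of each scalar multiplication, and the level sets of the forms, the pairings, the evaluations $Q(u)$, and $\varphi$. Further relations will be added below.

We use first-order formulas with counting quantifiers and $2K$ reusable variables. A \emph{base} is a tuple $A$ of at most $K$ vectors. A relation is \emph{definable over $A$} if such a formula with parameters $A$ defines it. The \emph{type} of a tuple $B$ over $A$ is the smallest set definable over $A$ that contains $B$. The Weisfeiler--Leman algorithm computes all types, with isomorphism-invariant names, in time $p^{O(K\ell)}$ \cite{CFI92}.

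Spans, annihilators, images and compositions of definable objects are definable. Any quantity obtained by counting definable sets depends only on the type of the parameters. A distribution is \emph{definable} over $A$ if it is constant on types over $A$. Products, marginals and definable images of such distributions are definable. So are conditional distributions, once the value conditioned on is appended to the base. All bases in the proofs below have length at most $2j+3L^2/2+O(L)<K$, and the lemmas are applied only in that range.

Let $s(B\mid A)$ be the logarithm of the size of the type of $B$ over $A$. For a definable distribution $X$, vectors $u,v$ of one sort, and a scalar $\lambda\ne0$, we have
\begin{gather*}
s(B,B'\mid A)=s(B\mid A)+s(B'\mid A,B),\qquad \E\,s(X\mid A)\le\HH(X),\\
s(u+v\mid A)\le s(u\mid A)+s(v\mid A),\qquad s(\lambda u\mid A)=s(u\mid A).
\end{gather*}

An $\F_p$-subspace of a sort $U$ is \emph{small} if its dimension is less than $\eps\ell_U$, and \emph{co-small} if its codimension is less than $\eps\ell_U$. The algorithm tests five properties. The first is:
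\begin{enumerate}[label=(P\arabic*),series=props]
\item Over every base, every definable subspace of a sort is small or co-small.
\end{enumerate}
Assume (P1). The sum of two small definable subspaces is not co-small, so it is small. Hence each sort has a largest small subspace $W_U(A)$ definable over $A$. Likewise it has a smallest co-small one, $U^\circ$. Both are $\F_q$-subspaces. The \emph{closure} of $A$ is $W(A)=\bigoplus_UW_U(A)$, and $w(A)$ is its dimension. The closure contains $\spn A$, grows with $A$, and depends only on $\spn A$.

The \emph{core} $\overline U=U^\circ/(U^\circ\cap W_U(A))$ has no proper nonzero definable subspace. For linear type, the cores of $U$ and $U^*$ are dual. If $U$ has a form, then $U^\circ=W_U(A)^\perp$, so $\overline U$ inherits a nondegenerate form. (Of a quadratic form in characteristic $2$ we keep only the polar form.) Thus the \emph{core flag} $0\le U^\circ\cap W_U(A)\le U^\circ\le U$ has one inherited piece, and its other pieces can be made plain. The remaining properties are required for all bases $A$ and $(A,B)$.
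\begin{enumerate}[label=(P\arabic*),resume=props]
\item Every definable $\F_p$-linear map between cores is a scalar in $\F_q$ if the two sorts are equal, and is zero otherwise.
\item Let $B'$ be uniform in the type of $B$ over $A$. Put $Y_{B'}=W_U(A,B')/W_U(A)$, and let $D$ be its dimension. For every sort $U$ and every subspace $Z\le U/W_U(A)$,
\[\E\dim(Y_{B'}\cap Z)\le(2D/\ell_U)\dim Z.\]
\item $w(A,B)-w(A)\le s(B\mid A)/\Lambda$.
\item $W(\emptyset)=0$.
\end{enumerate}

\begin{theorem}\label{thm:rigid}
If (P1)--(P5) hold, then some space $U$ is even symplectic and some element of $\cQ(U)$ is definable without parameters.
\end{theorem}

\subsection{The algorithm}

\begin{framed}
\noindent\textbf{Refinement Algorithm}

\noindent\textbf{Input:} The function $\varphi$.\qquad\textbf{Output:} A paid or free outcome.
\begin{enumerate}
\item Compute all types. If (P1) or (P2) fails, return the resulting refinements.
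\item If (P3) fails, add relations for the subspaces that witness this, and go to Step 1.
\item If (P4) fails, return the resulting refinements.
\item If (P5) fails, return the first nonzero $W_U(\emptyset)$ and the core flag of its space.
\item Return the first quadratic form, in the order of names, whose type is a singleton.
\end{enumerate}
\end{framed}

\begin{proof}[Proof of Theorem~\ref{thm:local}, assuming Theorem~\ref{thm:rigid}]
We give the details of Steps 1--3. Each step uses all bases at which the property fails, and breaks ties by names of types. This makes it equivariant.

\emph{Property (P1).} Build a maximal chain of subspaces definable over $A$, always adjoining the type that gives the smallest strictly larger span. If one piece has dimension greater than $(1-\eps)\ell_U$, the Jordan--H\"older theorem for modular lattices gives (P1) for $A$ and $U$. Otherwise the chain, dualized if necessary, is a refinement of kind (R1).

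\emph{Property (P2).} A nonzero definable map between cores is an isomorphism. Its graph is spanned by the image of a single type of pairs, so all such maps can be listed. The definable endomorphisms of a core form a finite division ring, hence a field. If this field is larger than $\F_q$, we obtain (R2); we list all identifications with a fixed copy of the field. An isomorphism between cores of different spaces gives (R4).

There remains an isomorphism $\overline U\to\overline U{}^*$ for linear type, with endomorphism field $\F_q$. This is a nondegenerate $\F_p$-bilinear form $b$. Replacing it by $b+b^T$ when that is nonzero, we have $b^T=\pm b$. Taking adjoints gives an automorphism $\sigma$ of $\F_q$ with $\sigma^2=1$. So $b=\Tr\beta$ for a $\sigma$-sesquilinear form $\beta$ with $\beta(v,u)=\pm\beta(u,v)^\sigma$. If $\sigma\ne1$, a scalar multiple of $\beta$ is Hermitian. If $\sigma=1$ and $p$ is odd, $\beta$ is alternating or the polar form of a quadratic form. If $\sigma=1$ and $p=2$, then $\{u:\beta(u,u)=0\}$ is a nonzero definable subspace, so $\beta$ is alternating. In each case we obtain (R3).

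\emph{Property (P3).} Let $\cT$ be the type of $B$. The function
\[Z\longmapsto\E\dim(Y_{B'}\cap Z)-(2D/\ell_U)\dim Z\]
is supermodular, so it has a unique smallest maximizer $Z_0$. Property (P3) says that $Z_0=0$. For $a=\ell_U(\ell_U+1)$ and $b=2D|\cT|(\ell_U+1)+1$, the space $Z_0$ is the unique maximizer of $a\sum_{B'}\dim(Y_{B'}\cap Z)-b\dim Z$.

Given a space $\mathcal B$ of matrices, the algorithm of \cite{IQS18} finds a subspace $M$ maximizing $\dim M-\dim\mathcal BM$ in deterministic polynomial time. Apply it to the maps $\bigoplus_{B'}Y_{B'}^{\,a}\to(U/W_U(A))^b$ spanned by the inclusions of one summand into one summand. Here $\mathcal BM$ always has the form $Z^b$, and the best $M$ for a given $Z$ is $\bigoplus(Y_{B'}\cap Z)^a$. So the algorithm finds $Z_0$. We may run it over an extension field, since the unique maximizer there is Galois invariant.

If $Z_0\ne0$, the maximum is positive, so $\dim Z_0<\ell_U/2$. Its preimage in $U$ is then neither co-small nor contained in $W_U(A)$, and thus is not definable over $A$. For each type of $(A,B)$, add the relation of all $(A,u)$ with $u$ in this preimage. The partition into types becomes strictly finer. This can happen only $p^{O(K\ell)}$ times.

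\emph{Property (P4).} If it fails, then in some sort $D>\log|\cT|/(4\Lambda)$. Start with $Z=W_U(A)$. While $\dim Z<\ell_U/4$, property (P3) provides $B'\in\cT$ such that adding $W_U(A,B')$ raises $\dim Z$ by at least $D/2$. After at most $\ell_U/D$ additions we have $\ell_U/4\le\dim Z\le\ell_U/2$, which gives (R1). List all sequences of at most $\ell_U/D$ members of $\cT$ whose sums have dimension in this range. There are $p^{O(\Lambda\ell)}$ sequences to try.

Step 4 gives (R5), and Step 5 succeeds by Theorem~\ref{thm:rigid}.
\end{proof}

For the rest of the paper we assume (P1)--(P5). By (P4),
\begin{equation}\label{eq:notiny}
s(u\mid A)\ge\Lambda e_U\qquad\text{for }u\in U\setminus W_U(A).
\end{equation}

\section{From approximate subspaces to definable subspaces}\label{sec:polar}

Let $X$ be a distribution on a sort, or on a product of two sorts, definable over $A$. Let $X'$ be an independent copy. A \emph{polarization step} tosses a fair coin. On heads it replaces $X$ by $X-X'$. On tails it draws $v$ according to $X-X'$, appends $v$ to the base, and replaces $X$ by $(X\mid X-X'=v)$.

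For a subspace $R$ put
\[a=\HH(X\bmod R),\qquad b=\HH(X+\un_R)-\HH(X),\qquad\rho_R(X)=\sqrt a+\sqrt b.\]
Then $\HH(X)=\dim R+a-b$ and $d[X;\un_R]=(a+b)/2$. Let $\rho(X)=\min_R\rho_R(X)$. Theorem~\ref{thm:pfr} gives $\rho(X)^2=O(d[X])$.

\begin{lemma}\label{lem:polar}
There is a constant $c>0$ with the following properties. Let $R$ attain $\rho(X)$.
\begin{enumerate}[label=(\alph*)]
\item After one step, the expected value of $\rho_R$ is at most $(1-c)\rho(X)$.
\item $X$ is within total variation $O(\rho(X))$ of the uniform distribution on a coset of $R$. If $\rho(X)\le c$, then $R$ and this coset are definable over $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $a^+,b^+$ be the values on heads, and $a^-,b^-$ the expected values on tails. By the chain rule, the expected entropy is unchanged and $a^++a^-\le2a$. Hence $b^++b^-\le2b$. Moreover
\[(a^+-a)-(b^+-b)=d[X]=\Omega(\rho(X)^2).\]
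So $|a^+-a|$ or $|b^+-b|$ is $\Omega(\rho(X)^2)$, while $a,b\le\rho(X)^2$. For $a>0$ we have
\[\sqrt{a^+}+\sqrt{2a-a^+}\le2\sqrt a-\frac{(a^+-a)^2}{4a^{3/2}},\]
and similarly for $b$. The claim follows by concavity of the square root.

(b) Some coset of $R$ has probability at least $p^{-a}$. Also $b$ is the relative entropy of $X$ with respect to $X+\un_R$, so Pinsker's inequality gives the first claim. For small $\rho(X)$, the subspace $R$ is the set of $z$ such that $X$ and $X+z$ are at total variation less than $1/2$. The coset is the one of probability greater than $1/2$. Both descriptions are definable.
\end{proof}

\begin{lemma}\label{lem:extract}
There are a tuple $B$ of length $O(L)$ with $s(B\mid A)=O(L\,\HH(X))$, and a subspace $R$ definable over $(A,B)$, such that $d[X;\un_R]=O(d[X])$.
\end{lemma}
\begin{proof}
Start with $X_0=X$, and let $R_t$ attain $\rho(X_t)$. By Lemma~\ref{lem:polar}(a) and Markov's inequality, we can choose a step such that $\rho_{R_t}(X_{t+1})\le(1-c/2)\rho(X_t)$, and such that any appended $v$ has $s(v\mid\text{current base})=O(\HH(X_t))$. After $O(L)$ steps $\rho(X_t)\le c$, and $R_t$ is definable.

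The triangle inequality through $X_{t+1}$ gives $d[\un_{R_t};\un_{R_{t+1}}]\le\rho(X_t)^2$. These bounds decrease geometrically. Hence $d[X;\un_{R_t}]$ and $d[X;X_t]$ are $O(d[X])$ for all $t$. In particular $\HH(X_t)=O(\HH(X))$, which gives the bound on $s(B\mid A)$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let the distributions below be definable over $A$.
\begin{enumerate}[label=(\alph*)]
\item If $X$ takes values in a sort $U$ and $\HH(X)\le\ell_U/2$, then
\[\HH(X\bmod W_U(A))=O\big(d[X]+L\,\HH(X)/\Lambda\big).\]
In particular, $\HH(X)=O(d[X]+\dim W_U(A))$.
\item If $X=(X_1,X_2)$ takes values in a product $U_1\times U_2$ of sorts and $\HH(X_2\mid X_1)\le\eps\ell$, then
\[\HH(X_2-\lambda X_1)=O(d[X]+\dim W_{U_2}(A))\]
for some $\lambda$. Here $\lambda$ is a scalar if $U_1=U_2$, and is the zero map otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
Both claims are trivial unless $d[X]$ is at most a small constant times $\ell$. Take $B$ and $R$ from Lemma~\ref{lem:extract}.

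(a) Since $\dim R\le\HH(X)+O(d[X])$, the space $R$ is not co-small. So it lies in $W_U(A,B)$. By (P4), its image modulo $W_U(A)$ has dimension at most $s(B\mid A)/\Lambda$. Projecting the bound on $d[X;\un_R]$ proves the claim.

(b) Work over $(A,B)$, and write $W_i=W_{U_i}(A,B)$. We have $\dim(R\cap U_2)\le\HH(X_2\mid X_1)+O(d[X])$, so $R\cap U_2\le W_2$. We claim that for some $\lambda$ the image of $R$ under $(u_1,u_2)\mapsto u_2-\lambda u_1$ has dimension at most $2\eps\ell$.

If the first projection of $R$ is small, take $\lambda=0$. Otherwise $R$ defines a linear map $U_1^\circ\to U_2/W_2$. Every nonzero definable subspace of $U_2/W_2$ contains $(U_2^\circ+W_2)/W_2\cong\overline U_2$. So the map kills the small space $U_1^\circ\cap W_1$, and it induces a map of cores. By (P2) this is some $\lambda$, which proves the claim.

It follows that $\HH(X_2-\lambda X_1)\le2\eps\ell+O(d[X])\le\ell_{U_2}/2$. Since $d[X_2-\lambda X_1]\le d[X]$, part (a) over the original base finishes the proof.
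\end{proof}

The last lemma of this section says that a definable subspace with many new dimensions must contain a vector of large type.

\begin{lemma}\label{lem:fat}
Let $Y\le U$ be a small subspace definable over $(A,x,y)$. Suppose $\dim Y\le\sigma$, and $s(u\mid A)\le\sigma$ for all $u\in Y$. Then the image of $Y$ in $U/W_U(A)$ has dimension $O(\eps\sigma)$.
\end{lemma}
\begin{proof}
Call this dimension $D$. We may assume $\sigma\le\ell_U/16$. Choose $(x,y)$ uniformly in its type over $A$, so that $Y$ becomes random. Given $Y$, let $\xi_1,\xi_2,\dots$ be independent and uniform in it. Every choice of $Y$ meets the same types, at most $p^\sigma$ of them. Hence $\HH(\xi_1)\le2\sigma$.

The entropies $\HH(\xi_{t+1}\mid\xi_1,\dots,\xi_t)$ are nonincreasing, and their successive differences are conditional mutual informations. So for some $0\le t<L^2$,
\[\II(\xi_{t+1};\xi_{t+2}\mid\xi_1,\dots,\xi_t)\le2\eps\sigma.\]
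Given $\xi_1,\dots,\xi_t$, the vectors $\xi_{t+1}$, $\xi_{t+2}$ and their sum have the same distribution. Put $B=(\xi_1,\dots,\xi_t,\xi_{t+1}+\xi_{t+2})$ and $X_B=(\xi_{t+1}\mid B)$. Using Fact~\ref{fact:bsg},
\[\E\,d[X_B]\le12\eps\sigma,\qquad\E\,\HH(X_B)\le2\sigma,\qquad\E\,s(B\mid A)\le2L^2\sigma.\]
Fix $B$ for which each quantity is at most four times its bound.

Given $B$ and $Y$, the vector $\xi_{t+1}$ is still uniform in $Y$. So $D\le\HH(X_B\bmod W_U(A))$. By Lemma~\ref{lem:approx}(a) over $(A,B)$, property (P4), and $\Lambda\ge L^4$,
\[D\le\HH(X_B\bmod W_U(A,B))+s(B\mid A)/\Lambda=O(\eps\sigma).\qedhere\]
\end{proof}

\section{Closures are spans}\label{sec:closure}

In this section we prove the following.

\begin{theorem}\label{thm:closure}
$W(A)=\spn A$ for every base of length at most $2j+L^2/2$.
\end{theorem}

Define the \emph{excess} of a vector, and of a base $A=(a_1,a_2,\dots)$, by
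\[\delta(u\mid A)=\dim\frac{W(A,u)}{W(A)+\spn u},\qquad\exc(A)=\sum_t\delta(a_t\mid a_1,\dots,a_{t-1}).\]
The contribution of a sort $U$ to any excess is a multiple of $e_U$. By (P5),
\begin{equation}\label{eq:Wsize}
\dim W_U(A)\le\exc(A)+Ke_U.
\end{equation}
We will also use
\begin{equation}\label{eq:inside}
\delta(u\mid A)\le2\eps\exc(A)\qquad\text{for }u\in W_U(A).
\end{equation}
Indeed, the left side is zero if $u\in\spn A$. Otherwise $\exc(A)\ge e_U$, so $s(u\mid A)\le\dim W_U(A)\le2K\exc(A)$, and (P4) applies.

\begin{lemma}\label{lem:indep}
Let $X$ be a distribution on a sort, definable over $A$. Let $Z\supseteq W(A)$ be a direct sum of small subspaces, one in each sort. Then
\[\E\dim\frac{W(A,X)+Z}{\spn X+Z}\ge(1-4\eps)\,\E\,\delta(X\mid A).\]
Consequently, one polarization step multiplies the expected excess by at least $1-4\eps$.
\end{lemma}
\begin{proof}
Treat each type of $X$ and each sort $U$ separately. Let $\delta_U$ be the contribution of $U$ to the excess. We may assume $\delta_U>0$, so that $Y=W_U(A,X)/W_U(A)$ has dimension at most $2\delta_U$. The contribution of $U$ to the left side is at least $\delta_U-\E\dim(Y\cap(Z_U/W_U(A)))$. By (P3), this is at least $(1-4\eps)\delta_U$.

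For independent samples $x,x'$ and $v=x-x'$,
\begin{align*}
\delta(v\mid A)+\delta(x\mid A,v)&\ge\dim\frac{W(A,x,x')}{W(A)+\spn{x,x'}}\\
&\ge\dim\frac{W(A,x)+\spn{x'}}{W(A)+\spn{x,x'}}+\dim\frac{W(A,x')+W(A,x)}{\spn{x'}+W(A,x)}.
\end{align*}
Apply the first claim to each of the last two terms.
\end{proof}

Next we move a nonzero excess from an arbitrary type, which may be very sparse, to a uniformly random vector of a co-small subspace.

\begin{lemma}\label{lem:generic}
Suppose Theorem~\ref{thm:closure} is false. Then there are a base $A$ of length at most $2j+L^2/2+O(L)$ and a co-small subspace $R$ of a sort, definable over $A$, with the following properties. For independent uniform $x,y\in R$ and $D=\E\,\delta(x\mid A)$,
\[D>0,\qquad\exc(A)=O(LD),\qquad\E\,\delta(x\mid A,y)\le\tfrac32D.\]
\end{lemma}
\begin{proof}
A shortest counterexample gives $A_0$ and $u$ with $\exc(A_0)=0$ and $\delta(u\mid A_0)\ge1$. Let $X_0$ be uniform on the type of $u$. Perform $T=O(L)$ random polarization steps, obtaining pairs $(A_t,X_t)$. By Lemma~\ref{lem:polar}, we can choose $T\ge1$ so that $\E\,\rho(X_T)\le n^{-4}$.

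Let $D_t=\E\,\delta(X_t\mid A_t)$, with the expectation taken over all choices. By Lemma~\ref{lem:indep} and $T\eps=o(1)$, we have $D_t\le2D_T$ for all $t\le T$. In particular $D_T\ge1/2$. The vector appended on tails has the same law as the new variable on heads. Therefore
\[\E\exc(A_T)\le\sum_{t=1}^TD_t\le2TD_T.\]

Outside an event of probability at most $n^{-2}$, the distribution $X_T$ is within total variation $O(n^{-2})$ of the uniform distribution on a definable coset of a definable subspace $R$. All excesses are at most $n$. So discarding that event and passing to the uniform distributions changes $D_T$ by $o(1)$.

If $R$ is small, the span of the coset is not co-small, so it lies in $W(A_T)$. By \eqref{eq:inside}, these outcomes contribute at most $4\eps TD_T=o(D_T)$. Thus the outcomes with co-small $R$ contribute at least $0.9D_T$.

On these outcomes, append a uniform element $x_0$ of the coset to $A_T$, obtaining $A$. Put $D(A)=\E_{x\in R}\,\delta(x\mid A)$, and note that $\delta(x\mid A)=\delta(x_0+x\mid A)$. Count all other outcomes as zero. Then Lemma~\ref{lem:indep} gives $\E\,D(A)\ge0.8D_T$, while $\E\exc(A)\le4TD_T$. With $\kappa=20T$, some outcome therefore satisfies
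\[D(A)\ge\tfrac14+\exc(A)/\kappa.\]

If $\E_{y\in R}\,D(A,y)>\frac32D(A)$, then some $y\in R$ has $D(A,y)\ge1.2D(A)+0.3\,\delta(y\mid A)$. Append it. This preserves $\exc(A)\le\kappa D(A)$. Since $D(A)\le n$, it can happen only $O(L)$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
Suppose the theorem is false, and take $A$, $R\le U_1$ and $D$ from Lemma~\ref{lem:generic}. Let $x,y$ be independent and uniform in $R$, and put $z=-x-y$. Abbreviate $W_x=W(A,x)$, $\delta(x)=\delta(x\mid A)$ and $s(u)=s(u\mid A)$.

\emph{Step 1: the three closures satisfy linear relations.} Put
\[Y=W_x\cap(W_y+W_z),\qquad\nu=\dim\frac{Y}{W(A)+\spn x}=\delta(x)-\dim\frac{W_x+W_y+W_z}{W_y+W_z}.\]
The last dimension is at most $\delta(z\mid A,y)-\dim\frac{W_y+W_z}{W_y+\spn z}$. By Lemmas~\ref{lem:indep} and~\ref{lem:generic}, it follows that $\E\,\nu\ge(\frac12-4\eps)D$.

The same dimension is at least $\dim\frac{W_x+W_z}{\spn x+W_z}-\delta(y)$. Hence
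\[\nu\le\delta(y)+\Big(\delta(x)-\dim\frac{W_x+W_z}{\spn x+W_z}\Big),\]
and the bracket is nonnegative with expectation at most $4\eps D$. So $\nu'=\min(\nu,\delta(y))$ satisfies
\[\E\,\nu'\ge0.4D,\qquad\E\,\nu'^2\le\E\,\delta(x)\delta(y)=D^2.\]
By the Paley--Zygmund inequality, $\nu\ge D/5$ with probability at least $0.04$. Fix a sort $U_2$ that contributes at least $D/20$ to $\nu$ with probability at least $0.01$. Let $Y_2=Y\cap U_2$ and $e=e_{U_2}$, and put $M=LD+Ke$. By \eqref{eq:Wsize}, $\E\dim W_{U_2}(A,x)=O(M)$.

\emph{Step 2: the relations involve only small types.} Given $x,y$, choose uniformly
\[(\xi,\eta,\zeta)\in W_{U_2}(A,x)\times W_{U_2}(A,y)\times W_{U_2}(A,z)\quad\text{with}\quad\xi+\eta+\zeta=0.\]
Then $\xi$ is uniform in $Y_2$. The variables $\mathbf a=(x,\xi)$, $\mathbf b=(y,\eta)$ and $\mathbf c=(z,\zeta)$ are exchangeable and sum to zero. Each has entropy at most $\dim R+O(M)$, and each pair has entropy at least $2\dim R$. So the mutual information of each pair is $O(M)$. By Fact~\ref{fact:bsg}, $\E\,d[(\mathbf a\mid\mathbf c)]=O(M)$.

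Since $s(\zeta\mid A,z)\le\dim W_{U_2}(A,z)$, property (P4) gives $\E\dim W_{U_2}(A,\mathbf c)=O(M)$. Apply Lemma~\ref{lem:approx}(b) over each base $(A,\mathbf c)$. It yields $\lambda=\lambda(\mathbf c)$, which we choose to depend only on the type of $\mathbf c$, with $\HH(\xi-\lambda x\mid\mathbf c)=O(M)$. Thus
\[\E\,s(\xi-\lambda x)\le\HH(\xi-\lambda x)\le O(M)+\II(\mathbf a;\mathbf c)+\HH(\lambda)=O(M).\]

\emph{Step 3: a subspace of vectors of small type.} By Markov's inequality, we can fix $x,y$ and $\sigma=O(M)$ such that:
\begin{itemize}
\item $U_2$ contributes at least $D/20$ to $\nu$, and $\dim Y_2\le\sigma$;
\item for more than half of the $\xi\in Y_2$, there is $\lambda$ with $s(\xi-\lambda x)\le\sigma$.
\end{itemize}
Every $\xi\in Y_2$ is a sum of two such elements. So for every $\xi\in Y_2$ there is $\lambda$ with $s(\xi-\lambda x)\le2\sigma$.

If $U_1\ne U_2$ or $s(x)\le6\sigma$, put $Y'=Y_2$. Otherwise put $Y'=\{u\in Y_2:s(u)\le2\sigma\}$. This set is closed under addition. Indeed, for $u,u'\in Y'$ there is $\lambda$ with $u+u'-\lambda x\in Y'$; then $s(\lambda x)\le6\sigma$, which forces $\lambda=0$. Also $Y'+\spn x=Y_2$.

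In either case $Y'$ is a small subspace definable over $(A,x,y)$. All its elements have $s(u)\le8\sigma$, and its image modulo $W(A)$ has dimension at least $D/20>0$. By \eqref{eq:notiny},
\[KL^2e\le8\sigma=O(LD+Ke).\]
So $Ke=o(LD)$, and $\sigma=O(LD)$. Lemma~\ref{lem:fat} now gives $D/20=O(\eps LD)=O(D/L)$, a contradiction.
\end{proof}

\section{The remaining quadratic form}\label{sec:end}

We prove Theorem~\ref{thm:rigid}. From here on $\eta=1/1000$, so that $q^K\le|U|^\eta$ for each sort $U$.

\begin{lemma}\label{lem:large}
If $|A|\le2j+L^2/4$ and $u\in U\setminus\spn A$, then $s(u\mid A)\ge(1-\eta)\ell_U$.
\end{lemma}
\begin{proof}
Suppose $h=s(u\mid A)<(1-\eta)\ell_U$, and let $X$ be uniform on the type of $u$. By Theorem~\ref{thm:closure} and \eqref{eq:notiny}, $h\ge\Lambda e_U$. Lemma~\ref{lem:extract} gives a subspace of dimension $h+O(d[X])$, definable over a base longer by $O(L)$. It is either co-small or, by Theorem~\ref{thm:closure}, of dimension at most $Ke_U$. In both cases $d[X]=\Omega(h)$.

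For an independent copy $X'$, it follows that
\[\E\,s(X\mid A,X-X')\le h-d[X]=(1-\Omega(1))h.\]
The event $X\in\spn{A,X-X'}$ implies $X'\in\spn{A,X}$, so it has probability at most $q^Kp^{-h}=o(1)$. Thus, over a base with one more vector, there is a type outside the span whose logarithmic size is $(1-\Omega(1))h$. Repeating this $O(L)$ times contradicts \eqref{eq:notiny}.
\end{proof}

By Fact~\ref{fact:classical}(b), every type $C$ over $A$ lies in one orbit $O$ of the stabilizer $\Gamma_A$. Call $|C|/|O|$ its \emph{density}. The density of the type of a tuple is the product of the densities of the types of its entries, each taken over the preceding ones.

For $\theta\colon U\to[-1,1]$ put $\theta_v(x)=\theta(x)\theta(x+v)$, and normalize Fourier coefficients as averages. The third Gowers norm is given by
\[\|\theta\|^8=\E_v\sum_{\chi\in U^*}|\widehat{\theta_v}(\chi)|^4.\]
Three applications of Cauchy--Schwarz give the standard inequality
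\begin{equation}\label{eq:gowers}
\big|\E\,\theta(\pm y_1\pm y_2\pm y_3)\,g_1g_2g_3\big|\le\|\theta\|,
\end{equation}
whenever each $g_i(y_1,y_2,y_3)$ is bounded by $1$ and independent of $y_i$.

\begin{lemma}\label{lem:gowers}
There are a base $A$ of length at most $j+O(L)$ and a type $C\subseteq U$ over $A$, of density $\alpha$ in its orbit $O$, such that $\theta=1_C-\alpha1_O$ has $\|\theta\|\ge|U|^{-8\eta}$.
\end{lemma}
\begin{proof}
As $\varphi$ is not invariant, some type of $j$-tuples has density less than $1$. Hence, over some base of length less than $j$, an orbit of vectors contains a type $C$ of density $\alpha\le1/2$. By Lemma~\ref{lem:large}, $\alpha\ge|U|^{-\eta}$. Suppose $\|\theta\|<|U|^{-8\eta}$.

Choose $y_3\in O$. Choose $u_1,u_2$ independent modulo $\spn{A,y_3}$, with all their form values and pairings with $A,y_3,u_1,u_2$ equal to zero. Put $y_1=y_3+u_1$, $y_2=y_3+u_2$ and $y_4=y_1+y_2-y_3$. All four $y_i$ lie in $O$. Let $\mathcal O$ be the $\Gamma_A$-orbit of $(y_1,y_2,y_3)$. By Lemma~\ref{lem:large}, $|\mathcal O|\ge|U|^{3-3\eta}$.

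At most a $3q^K/|U|$ fraction of triples are dependent modulo $\spn A$. For the others, membership in $\mathcal O$ is decided by form values and pairings. Whichever three of the $y_i$ we take as coordinates, each of these values involves at most two coordinates. So \eqref{eq:gowers} lets us replace $1_C$ by $\alpha1_O$ one factor at a time:
\[\E\Big[1_{\mathcal O}\prod_{i=1}^41_C(y_i)\Big]=\alpha^4\,\E\,1_{\mathcal O}+O(|U|^{-8\eta})=(1+o(1))\,\alpha^4\,\E\,1_{\mathcal O}.\]

The triples counted here form a nonempty definable set. Any type inside it has density at most $(1+o(1))\alpha^4$. Therefore one of its entries has density at most $\alpha^{5/4}$, over a base longer by at most two. By Lemma~\ref{lem:large}, this can be repeated only $O(L)$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Take $A$ and $\theta$ from Lemma~\ref{lem:gowers}. The function $\widehat{\theta_v}$ is constant on types over $(A,v)$. By Parseval's identity and Lemma~\ref{lem:large}, the characters outside $\spn{A,v}$ contribute at most $|U|^{\eta-1}$ to $\|\theta\|^8$. There are at most $|U|^\eta$ other characters. Those in $\spn A$ are constant on the support of $\theta$. Hence there is an $S(U)$-invariant $\F_p$-bilinear form $b$ with
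\begin{equation}\label{eq:bias}
\E_{x,v,h}\,\theta(x)\theta(x+v)\theta(x+h)\theta(x+v+h)\,\psi(b(v,h))\ge|U|^{-66\eta}.
\end{equation}
Here $b=0$ for linear type. Otherwise $b$ is the trace of a scalar multiple of the given sesquilinear form.

We claim that $b$ is symmetric. If not, $b-b^T$ is nondegenerate, because $U$ is irreducible. Fix a suitable $x$ in \eqref{eq:bias} and apply Cauchy--Schwarz in $v$, introducing a second copy $h'$ of $h$. Substitute $v=v'-h-h'$ and fix a suitable $v'$. This gives functions $g_1,g_2$ bounded by $1$ with
\[|U|^{-132\eta}\le\big|\E_{h,h'}\,g_1(h)g_2(h')\,\psi\big(b(h,h')-b(h',h)\big)\big|\le|U|^{-1/2},\]
a contradiction. If $p=2$, then $u\mapsto b(u,u)$ is an invariant linear form, so it vanishes.

Consequently the set $\cQ_b$ of functions $Q\colon U\to\F_p$ with $Q(u+v)=Q(u)+Q(v)+b(u,v)$ is nonempty. It is an affine space over $U^*$, and the functions $\psi(Q)$ form an orthonormal basis. The left side of \eqref{eq:bias} equals $\sum_{Q\in\cQ_b}|\E\,\theta\psi(Q)|^4$. Let $\mathcal M_A$ be the set of $Q$ maximizing $|\E\,\theta\psi(Q)|$. By Parseval's identity the maximum is at least $|U|^{-33\eta}$, and $|\mathcal M_A|\le|U|^{66\eta}$.

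Suppose $S(U)$ fixes some $Q_0\in\cQ_b$. Then $Q_0$ is constant on types, so $\mathcal M_A-Q_0\subseteq U^*$ is definable over $A$. By Lemma~\ref{lem:large}, it lies in $\spn A$. So each $Q\in\mathcal M_A$ is constant on $O$, and $\E\,\theta\psi(Q)=0$. This is impossible. By Fact~\ref{fact:classical}(c), $U$ is therefore even symplectic, and $b\ne0$. We may identify $\cQ_b$ with $\cQ(U)$, and then $\mathcal M_A$ is definable over $A$.

It remains to remove the parameters. Let $A'$ have the same type as $A$. The set $\mathcal M_A-\mathcal M_{A'}$ is definable over $(A,A')$ and has size at most $|U|^{132\eta}$. By Lemma~\ref{lem:large}, it lies in $\spn{A,A'}$. So the sets $\mathcal M_{A'}+(\spn{A'}\cap U)$ have size at most $q^K$, and any two of them meet.

Some form thus lies in the set of $A'$ for at least a $q^{-K}$ fraction of the tuples $A'$. At most $q^{2K}$ forms have this property. They constitute a set definable without parameters, and its difference set has size at most $|U|^{4\eta}$. By Lemma~\ref{lem:large}, that difference set is $\{0\}$. Hence there is exactly one such form, and it is definable.
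\end{proof}

This completes the proofs of Theorems~\ref{thm:local}, \ref{thm:refine} and~\ref{thm:main}.

\begin{thebibliography}{BGNRS22}\small
\bibitem[ASSV24]{ASSV24} E. Abbe, C. Sandon, V. Shashkov and M. Viazovska. Polynomial Freiman--Ruzsa, Reed--Muller codes and Shannon capacity. Preprint, 2024.
\bibitem[Ar{\i}09]{Ari09} E. Ar{\i}kan. Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels. \emph{IEEE Trans. Inform. Theory} 55, 2009.
\bibitem[Bab16]{Bab16} L. Babai. Graph isomorphism in quasipolynomial time. \emph{STOC}, 2016.
\bibitem[BCGQ11]{BCGQ11} L. Babai, P. Codenotti, J. A. Grochow and Y. Qiao. Code equivalence and group isomorphism. \emph{SODA}, 2011.
\bibitem[BDBP03]{BDBP03} A. Biryukov, C. De Canni\`ere, A. Braeken and B. Preneel. A toolbox for cryptanalysis: linear and affine equivalence algorithms. \emph{EUROCRYPT}, 2003.
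\bibitem[BGNRS22]{BGNRS22} J. B{\l}asiok, V. Guruswami, P. Nakkiran, A. Rudra and M. Sudan. General strong polarization. \emph{J. ACM} 69, 2022.
\bibitem[CFI92]{CFI92} J.-Y. Cai, M. F\"urer and N. Immerman. An optimal lower bound on the number of variables for graph identification. \emph{Combinatorica} 12, 1992.
\bibitem[CH03]{CH03} G. Cherlin and E. Hrushovski. \emph{Finite Structures with Few Types}. Princeton University Press, 2003.
\bibitem[Din18]{Din18} I. Dinur. An improved affine equivalence algorithm for random permutations. \emph{EUROCRYPT}, 2018.
\bibitem[GGMT24]{GGMT24} W. T. Gowers, B. Green, F. Manners and T. Tao. Marton's conjecture in abelian groups with bounded torsion. arXiv:2404.02244, 2024.
\bibitem[GGMT25]{GGMT25} W. T. Gowers, B. Green, F. Manners and T. Tao. On a conjecture of Marton. \emph{Ann. of Math.} 201, 2025.
\bibitem[GIQS26]{GIQS26} J. A. Grochow, G. Ivanyos, Y. Qiao and X. Sun. Beyond odd characteristic: Faster isomorphism testing of 2-groups of Frattini class 2. arXiv:2610.00874, 2026.
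\bibitem[GT08]{GT08} B. Green and T. Tao. An inverse theorem for the Gowers $U^3(G)$ norm. \emph{Proc. Edinb. Math. Soc.} 51, 2008.
\bibitem[HJ26]{HJ26} M. Hajiaghayi and M. JafariRaviz. Deterministic $n^{O(\log n)}$ graph isomorphism algorithm via inherited decompositions. arXiv:2611.01399, 2026.
\bibitem[IMQSZ24]{IMQSZ24} G. Ivanyos, E. Mendoza, Y. Qiao, X. Sun and C. Zhang. Faster isomorphism testing of $p$-groups of Frattini class 2. \emph{FOCS}, 2024.
\bibitem[IQS18]{IQS18} G. Ivanyos, Y. Qiao and K. V. Subrahmanyam. Constructive non-commutative rank computation is in deterministic polynomial time. \emph{Comput. Complexity} 27, 2018.
\bibitem[JP76]{JP76} W. Jones and B. Parshall. On the 1-cohomology of finite groups of Lie type. In \emph{Proceedings of the Conference on Finite Groups}, Academic Press, 1976.
\bibitem[Luk82]{Luk82} E. M. Luks. Isomorphism of graphs of bounded valence can be tested in polynomial time. \emph{J. Comput. System Sci.} 25, 1982.
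\bibitem[Luk99]{Luk99} E. M. Luks. Hypergraph isomorphism and structural equivalence of Boolean functions. \emph{STOC}, 1999.
\bibitem[Mil78]{Mil78} G. L. Miller. On the $n^{\log n}$ isomorphism technique. \emph{STOC}, 1978.
\bibitem[QZ26]{QZ26} Qiao and Zhang. Work of 2026 giving a polynomial-time algorithm for finite group isomorphism; its Theorem 9.1 is quoted in \cite{ZWZ26}.
\bibitem[Sam07]{Sam07} A. Samorodnitsky. Low-degree tests at large distances. \emph{STOC}, 2007.
\bibitem[Ser03]{Ser03} \'A. Seress. \emph{Permutation Group Algorithms}. Cambridge University Press, 2003.
\bibitem[Sun23]{Sun23} X. Sun. Faster isomorphism for $p$-groups of class 2 and exponent $p$. \emph{STOC}, 2023.
\bibitem[Sun26]{Sun26} X. Sun. Faster isomorphism for groups of class 2. arXiv:2611.05920, 2026.
\bibitem[Tay92]{Tay92} D. E. Taylor. \emph{The Geometry of the Classical Groups}. Heldermann, 1992.
\bibitem[ZWZ26]{ZWZ26} W. Zhang, Z. Wang and J. Zhuang. On applications of polynomial-time group isomorphism algorithm. arXiv:2611.18084, 2026.
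\end{thebibliography}

\end{document}
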